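# Submetries, eigenfunctions and restriction theorems of Chevalley type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a compact normal homogeneous space be decomposed into equidistant submanifolds. We show that the finite sums of eigenfunctions of the Laplacian which are constant on these submanifolds can be recognized from the metric of the quotient alone. They are the functions of exponential type along its geodesics. It follows that the restriction theorem of Heintze, Liu and Olmos for normal homogeneous spaces holds for isoparametric submanifolds with arbitrary sections. It also follows that representations with isometric orbit spaces have isomorphic graded algebras of invariants, and that isometries between orbit spaces or leaf spaces preserve smooth functions and basic forms. This answers questions of Alexandrino and Lytchak.

*Key words and phrases.* Isoparametric submanifolds, Chevalley restriction theorem, submetries, orbit spaces, functions of exponential type.

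## 1. Introduction

A map $\sigma:X\to Y$ from a complete Riemannian manifold onto a metric space is a *manifold submetry* if it maps every ball $B(x,r)$ onto $B(\sigma x,r)$ and if its fibres are smooth submanifolds. A fibre may be disconnected, but its components must have the same dimension. Examples are the orbit maps of closed groups of isometries and the projections onto the leaf spaces of singular Riemannian foliations with closed leaves. A function on $X$ is *basic* if it is constant on the fibres. We identify basic functions with functions on $Y$ and mark spaces of basic functions by a superscript $\sigma$. We write $C^\Delta(X)$ for the space of finite sums of eigenfunctions of the Laplacian.

Chevalley's restriction theorem compares two such maps with the same base, namely $\mathfrak g\to\mathfrak g/G$ and $\mathfrak t\to\mathfrak t/W$. It says that they have the same basic polynomials. Heintze, Liu and Olmos [HLO] found a compact analogue for isoparametric submanifolds with *flat* sections. Their proof lifts the submanifold to a Hilbert space, computes its mean curvature there, and uses Fourier series on a section. Our first result removes the flatness assumption (Theorem 6.2). A superscript $M$ marks the functions which are constant on the parallel manifolds of $M$, or on their intersections with the section.

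**Theorem A** *Let $X$ be a compact normal homogeneous space and $M$ a compact connected isoparametric submanifold whose parallel manifolds decompose $X$. Let $\Sigma$ be a section, flat or not. Then restriction is an isomorphism of algebras $C^\Delta(X)^M\to C^\Delta(\Sigma)^M$.*

This is a consequence of a theorem in which no sections appear. The projections of the geodesics orthogonal to the fibres of $\sigma$ depend only on the metric of $Y$, and we call them the geodesics of $Y$. Let $\mathcal P_R(Y)$ consist of the bounded continuous functions on $Y$ whose restriction to each geodesic extends to an entire function of exponential type at most $R$. Let $\mathcal P(Y)$ be the union of these spaces. Our main result is the following (Theorem 4.1).

**Theorem B** *For every manifold submetry $\sigma:X\to Y$ of a compact normal homogeneous space $X=G/H$,*
$$C^\Delta(X)^\sigma=\mathcal P(Y).$$
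*More precisely, $\mathcal P_R(Y)$ consists of the basic functions which involve only representations of $G$ whose highest weight has norm at most $R$.*

Hence any two manifold submetries from such spaces onto $Y$ define the same algebra of functions on $Y$, even if there is no map between the total spaces. Applied to spheres, this has consequences for arbitrary ambient manifolds (Chapter 7 and the Appendix).

**Theorem C**

*(i) Orthogonal representations of compact groups with isometric orbit spaces have isomorphic graded algebras of invariant polynomials.*

*(ii) Two manifold submetries from complete Riemannian manifolds onto the same metric space have the same smooth basic functions.*

*(iii) If each of them is an orbit map or comes from a singular Riemannian foliation with closed leaves, then they also have the same basic differential forms.*

Part (i) extends Chevalley's theorem and the compact case of the theorem of Luna and Richardson [LuR] to arbitrary isometries of orbit spaces. Parts (ii) and (iii) give affirmative answers to Questions 1.1, 2.2 and 3.3 of Alexandrino and Lytchak [AL]. These authors proved (ii) for quotients which are Riemannian orbifolds and for orbit spaces of dimension at most three. They also observed that invariant polynomials are polynomial along shortest paths, and suggested looking for a metric description of them. Alexandrino and Radeschi [AR] proved that an isometry of leaf spaces is smooth if it preserves the codimension of the leaves, or if there is no boundary. For polar foliations, a restriction theorem for smooth functions and forms is due to Alexandrino and Gorodski [AG].

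The closest earlier work on $C^\Delta(X)^\sigma$ is that of Lin, Mendes and Radeschi [LMR2], which extends results of [LyR] and [MR2] from spheres to normal homogeneous spaces. They show that averaging over the fibres commutes with the Laplacian, and deduce that basic eigenfunctions separate the fibres. We use this commutation. For Theorem C we need it only on spheres.

The proof of Theorem B is a dimension count. Weyl's law bounds the number of basic eigenfunctions from below, as in [BH] and [LMR1]. A rescaling argument bounds $\dim\mathcal P_R(Y)$ from above, in the manner of Landau [La] and Berman [Be]. The two bounds have the same leading term. Applying this to the powers of a function shows that it has no poles on the complexification of $G$. This last step is modelled on Rees' characterization of integral dependence by multiplicities [Re].

Theorem 7.1 of [HLO] is stated for a formally larger class of ambient spaces, the compact bases of Riemannian submersions with minimal fibres from a Hilbert space. The equality in Theorem B extends to the examples of such spaces given there (Remark (i) in Chapter 4). We do not prove Theorems A and B for the whole class.

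## 2. Manifold submetries and functions of exponential type

Ambient manifolds are connected and complete, and functions on them are real valued. We put $\Delta=-\operatorname{div}\operatorname{grad}$ and denote the supremum norm by $\|\cdot\|$. A compact normal homogeneous space is written as $X=G/H$, where $G$ is compact and connected with a biinvariant metric and $G\to X$ is a Riemannian submersion. A manifold submetry $V\to C$ of a euclidean space is *conical* if it is the cone over a manifold submetry of the unit sphere.

We use the following facts about a manifold submetry $\sigma:X\to Y$. For the first three see [BGP], [KL] and [MR2], Section 3 and Appendix B.

**(S1)** $Y$ is locally an Alexandrov space, of nonnegative curvature if $X$ is. Let $k=\dim Y$. The points with euclidean tangent cone form an open dense set $Y_0$, whose complement has $k$-dimensional Hausdorff measure zero. $Y_0$ is a smooth Riemannian manifold, and $\sigma$ is a smooth Riemannian submersion over it.

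**(S2)** If $p$ lies in the fibre $L=\sigma^{-1}(y)$, the differential of $\sigma$ is a conical manifold submetry $\sigma_p:\nu_pL\to T_yY$.

**(S3)** Call a geodesic of $X$ *horizontal* if it starts orthogonally to a fibre. The projections $c:\mathbb R\to Y$ of the horizontal unit speed geodesics are the *geodesics of $Y$*. They are determined by their initial directions and depend only on the metric of $Y$ ([MR2], Proposition 14, where they are called quotient geodesics). They extend the shortest paths of $Y$ and the Riemannian geodesics of $Y_0$. In particular the metric defines a map $\exp_y:T_yY\to Y$, which is a homeomorphism between small balls and satisfies
$$\sigma\circ\exp_p=\exp_y\circ\,\sigma_p\quad\text{on }\nu_pL,\ \text{ for all }p\in L .$$

**(S4)** If $X$ is compact and normal homogeneous, then averaging over the fibres is the orthogonal projection of $L^2(X)$ onto the basic functions. It preserves smoothness and commutes with $\Delta$ ([LMR2], Theorem B and Lemma 26). For orbit maps this is clear, and for spheres it is proved in [LyR] and [MR2].

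For $R\ge0$ let $\mathcal B_R$ be the space of functions $u:\mathbb R\to\mathbb R$ which extend to entire functions with $|u(z)|\le Ce^{R|\operatorname{Im}z|}$ for some $C$. We recall some classical facts ([Boa]). One may take $C=\|u\|$, and Bernstein's inequality $\|u'\|\le R\|u\|$ holds. A bounded continuous function lies in $\mathcal B_R$ if and only if its Fourier transform is supported in $[-R,R]$. A smooth function lies in $\mathcal B_R$ if $\|u^{(j)}\|\le CR^j$ for all $j\ge 0$. By Montel's theorem $\mathcal B_R$ is closed under bounded pointwise limits.

**Definition** $\mathcal P_R(Y)$ is the space of bounded continuous functions $f$ on $Y$ with $f\circ c\in\mathcal B_R$ for every geodesic $c$ of $Y$. We put $\mathcal P(Y)=\bigcup_R\mathcal P_R(Y)$.

The definition applies to $X$ itself, as the base of the identity map. Clearly
$$\mathcal P_R(X)^\sigma\subset\mathcal P_R(Y),\qquad \mathcal P_R(Y)\cdot\mathcal P_S(Y)\subset\mathcal P_{R+S}(Y).$$
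By Bernstein's inequality, every $f\in\mathcal P_R(Y)$ is Lipschitz with constant $R\|f\|$.

Now let $X=G/H$ be compact and normal homogeneous. We normalize weights so that an element $\xi$ of a maximal abelian subalgebra acts on the weight space of $\mu$ by $i\mu(\xi)$. Let $\mathcal M_R(G)$ consist of the real functions in the span of the coefficients of the irreducible representations with highest weight $|\mu|\le R$. Let $\mathcal M_R(X)$ consist of the functions on $X$ whose pull back lies in $\mathcal M_R(G)$. Using the polar decomposition of the complexification $G^{\mathbb C}$, we define a continuous function $\ell$ on it by
$$\ell(g\exp i\xi)=|\xi|,\qquad g\in G,\ \xi\in\mathfrak g .$$

**Lemma 2.1**

*(i) $C^\Delta(X)=\bigcup_R\mathcal M_R(X)$, and the eigenfunctions with eigenvalue at most $R^2$ lie in $\mathcal M_R(X)$.*

*(ii) $\mathcal M_R(X)\subset\mathcal P_R(X)$.*

*(iii) Each $a\in\mathcal M_R(G)$ extends holomorphically to $G^{\mathbb C}$, and $|a|\le\|a\|e^{R\ell}$ there.*

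**Proof**: The fibres of $G\to X$ are totally geodesic, so pulling back commutes with the Laplacians. A coefficient belonging to $\mu$ has eigenvalue $|\mu|^2+2\langle\mu,\varrho\rangle\ge|\mu|^2$, where $\varrho$ is half the sum of the positive roots. Hence (i) follows from the Peter-Weyl theorem.

No weight is longer than the highest one. So for $a\in\mathcal M_R(G)$, the function $t\mapsto a(g\exp t\xi)$ is a trigonometric sum with frequencies at most $R|\xi|$, and lies in $\mathcal B_{R|\xi|}$. This gives (ii), since the geodesics of $X$ are projections of such curves with $|\xi|=1$. Evaluation at $t=i$ gives (iii). ∎

## 3. Counting functions of bounded type

In this chapter $\sigma:X\to Y$ is a manifold submetry of a compact normal homogeneous space, with $k=\dim Y\ge1$. We use the $k$-dimensional Hausdorff measure on $Y$ and put
$$\kappa=(2\pi)^{-k}\omega_k\operatorname{vol}Y>0,$$
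where $\omega_k$ is the volume of the unit ball in $\mathbb R^k$.

**Proposition 3.1** *$\mathcal P_R(Y)$ is finite dimensional, and $\limsup_{R\to\infty}R^{-k}\dim\mathcal P_R(Y)\le\kappa$.*

**Proof**: We may assume $R\ge1/\operatorname{diam}Y$. If $f\in\mathcal P_R(Y)$, then $|f|\ge\|f\|/2$ on the ball of radius $1/(2R)$ around a maximum of $|f|$. By the Bishop-Gromov inequality this ball has volume at least $(2R\operatorname{diam}Y)^{-k}\operatorname{vol}Y$. Hence
$$\|f\|^2\le CR^k\int_Yf^2 \tag{3.1}$$
with $C$ independent of $R$ and $f$. Put
$$K_R(y)=\sup\Big\{f(y)^2\ \Big|\ f\in\mathcal P_R(Y),\ \int_Yf^2=1\Big\}\le CR^k.$$
For orthonormal $f_1,\dots,f_N\in\mathcal P_R(Y)$ we have $\sum f_i^2\le K_R$, and integration bounds $N$. For an orthonormal basis equality holds, so $\dim\mathcal P_R(Y)=\int_YK_R$. By Fatou's lemma and (S1) it suffices to prove
$$\limsup_{R\to\infty}R^{-k}K_R(y)\le(2\pi)^{-k}\omega_k\quad\text{for }y\in Y_0. \tag{3.2}$$

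Let $R_j\to\infty$ be a sequence realizing the upper limit. Choose $f_j\in\mathcal P_{R_j}(Y)$ with $\int f_j^2=R_j^{-k}$ and $f_j(y)^2=R_j^{-k}K_{R_j}(y)$. By (3.1) the $f_j$ are uniformly bounded. The functions
$$u_j(x)=f_j(\exp_y(x/R_j)),\qquad x\in T_yY=\mathbb R^k,$$
are therefore uniformly Lipschitz on compact sets. A subsequence converges locally uniformly to a bounded continuous function $u$.

In these coordinates the metric of $Y_0$, multiplied by $R_j^2$, converges smoothly to the euclidean one. Hence $\int u^2\le1$, and every unit speed line in $\mathbb R^k$ is a locally uniform limit of rescaled geodesics $t\mapsto c_j(t/R_j)$ of $Y$. The functions $t\mapsto f_j(c_j(t/R_j))$ lie in $\mathcal B_1$ and are uniformly bounded. So the restriction of $u$ to every line lies in $\mathcal B_1$.

Let $v$ be a unit vector and $\chi$ a Schwartz function on $\mathbb R$ whose Fourier transform has compact support disjoint from $[-1,1]$. Then $\int\chi(t)u(x-tv)\,dt=0$ for all $x$, and thus $\hat\chi(\langle\xi,v\rangle)\hat u(\xi)=0$ for almost all $\xi$. Countably many choices of $v$ and $\chi$ show that $\hat u$ vanishes outside the unit ball. By Cauchy-Schwarz and Plancherel,
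$$u(0)^2=\Big|(2\pi)^{-k}\int_{|\xi|\le1}\hat u\Big|^2\le(2\pi)^{-k}\omega_k\int u^2\le(2\pi)^{-k}\omega_k .$$
This proves (3.2). ∎

Let $\mathcal A_R$ be the span of the basic eigenfunctions on $X$ with eigenvalue at most $R^2$. The next estimate is the easy half of Weyl's law for basic functions (cf. [BH], [LMR1]).

**Proposition 3.2** $\liminf_{R\to\infty}R^{-k}\dim\mathcal A_R\ge\kappa$.

**Proof**: By (S4), the space of basic $L^2$-functions has an orthonormal basis of eigenfunctions, and their eigenvalues obey the min-max principle for basic test functions. Let $\Omega$ be a relatively compact domain with smooth boundary in $Y_0$. The volume $v(y)$ of $\sigma^{-1}(y)$ is smooth and positive on $Y_0$. For $f\in C_c^\infty(\Omega)$,
$$\int_Xf^2=\int_\Omega f^2v,\qquad\int_X|\operatorname{grad}f|^2=\int_\Omega|\operatorname{grad}f|^2v .$$
Thus $\dim\mathcal A_R$ is at least the number of Dirichlet eigenvalues $\le R^2$ of $-v^{-1}\operatorname{div}(v\operatorname{grad})$ on $\Omega$. This operator has the same principal symbol as the Laplacian. By the classical Weyl law that number is asymptotic to $(2\pi)^{-k}\omega_k\operatorname{vol}(\Omega)R^k$. Now let $\Omega$ exhaust $Y_0$. ∎

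By Lemma 2.1 we have $\mathcal A_R\subset\mathcal P_R(Y)$. The two propositions therefore give:

**Corollary 3.3** *As $R\to\infty$, $\dim\mathcal A_R\sim\kappa R^k$, and the codimension of $\mathcal A_R$ in $\mathcal P_R(Y)$ is $o(R^k)$.*

## 4. A metric description of the basic eigenfunctions

**Theorem 4.1** *Let $\sigma:X\to Y$ be a manifold submetry of a compact normal homogeneous space $X=G/H$. Then for all $S\ge0$,*
$$\mathcal M_S(X)^\sigma=\mathcal P_S(X)^\sigma=\mathcal P_S(Y).$$
*In particular $C^\Delta(X)^\sigma=\mathcal P(Y)$.*

**Proof**: We may assume $k\ge1$. The inclusions from left to right are known. Let $f\in\mathcal P_S(Y)$ with $\|f\|=1$. We have to show that $f$, as a function on $G$, lies in $\mathcal M_S(G)$.

(i) Multiplication by $f$ induces a linear map
$$\mathcal A_R\to\mathcal P_{R+S}(Y)/\mathcal A_{R+S}.$$
By Corollary 3.3 it has a nontrivial kernel for large $R$. So there are $a\in\mathcal A_R\setminus\{0\}$ and $b\in\mathcal A_{R+S}$ with $fa=b$.

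In the same way, for fixed $\varepsilon>0$, multiplication by $f^m$ induces a map
$$\mathcal A_{\varepsilon m}\to\mathcal P_{(S+\varepsilon)m}(Y)/\mathcal A_{(S+\varepsilon)m}.$$
The dimension on the left is asymptotic to $\kappa\varepsilon^km^k$, and that on the right is $o(m^k)$. So this map has a nontrivial kernel for all large $m$. Letting $\varepsilon$ decrease slowly, we obtain $\varepsilon_m\to0$ and, for all large $m$, functions
$$a_m\in\mathcal A_{\varepsilon_mm},\qquad b_m=f^ma_m\in\mathcal A_{(S+\varepsilon_m)m},\qquad\|a_m\|=1,\quad\|b_m\|\le1 .$$

(ii) We pull $a,b,a_m,b_m$ back to $G$ and extend them holomorphically to $G^{\mathbb C}$. The identity $b^ma_m=a^mb_m$ holds on $G$, and hence on $G^{\mathbb C}$. Put
$$F=b/a,\qquad h_m=\tfrac1m\log|a_m| .$$
By Lemma 2.1 (iii),
$$h_m\le\varepsilon_m\ell,\qquad\max_Gh_m=0,$$
and, wherever $a\,a_m\ne0$,
$$\log|F|\le(S+\varepsilon_m)\ell-h_m . \tag{4.1}$$

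The $h_m$ are plurisubharmonic on the connected manifold $G^{\mathbb C}$. They are locally uniformly bounded above and do not tend to $-\infty$ uniformly on $G$. By the compactness theorem for such functions, a subsequence converges in $L^1_{\rm loc}$ and almost everywhere to a plurisubharmonic function $h$, and clearly $h\le0$. Hartogs' lemma gives
$$\max_Gh\ge\limsup_m\,\max_Gh_m=0 .$$
(For both results see [Hö], Theorems 3.2.12 and 3.2.13.) So $h$ attains its maximum, and therefore vanishes identically.

Now (4.1) yields $|F|\le e^{S\ell}$ almost everywhere, and by continuity wherever $a\ne0$. By Riemann's extension theorem $F$ is holomorphic on all of $G^{\mathbb C}$ and satisfies the same bound. On $G$ it agrees with $f$ where $a\neq 0$. This set is dense in $G$, so $F=f$ on $G$.

(iii) For $g\in G$ and a unit vector $\xi\in\mathfrak g$ we have $\ell(g\exp z\xi)=|\operatorname{Im}z|$. Hence $f\in\mathcal P_S(G)$. This space is invariant under left and right translations. It is finite dimensional by Proposition 3.1, applied to the identity of $G$. So its complexification is the sum of the full coefficient spaces of certain irreducible representations. If $\mu\ne0$ is the highest weight of one of them, a suitable coefficient restricts to $e^{i|\mu|t}$ on a unit speed one-parameter subgroup. Therefore $|\mu|\le S$, and $f\in\mathcal M_S(G)$. ∎

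**Remarks**:

(i) Let $\hat X\to X$ be a Riemannian submersion with minimal fibres, where $\hat X$ is compact and normal homogeneous. Pulling back then commutes with the Laplacians. So $C^\Delta(X)^\sigma=\mathcal P(Y)$ also holds for every manifold submetry of $X$. This covers the double quotients with minimal fibres considered in Chapter 5 of [HLO].

(ii) The algebra $\mathcal P(Y)$ is finitely generated (cf. [LMR2], Question 2). Indeed, averaging makes it a direct summand, as a module over itself, of the finitely generated algebra $C^\Delta(X)$. Such subalgebras are finitely generated by a theorem of Hashimoto [Ha].

(iii) The fibres have to be manifolds. On $S^2$, the distance $\sigma$ from the half circle $\{z=0,\ y\ge0\}$ is a submetry onto $[0,\pi/2]$. Regard this interval as a quotient of the unit circle. Then $\sin^2t$ belongs to $\mathcal P_2([0,\pi/2])$, but $\sin^2\sigma=z^2+\min(y,0)^2$ is not smooth.

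## 5. Isoparametric submanifolds with arbitrary sections

Following [HLO], a submanifold $M\subset X$ is *isoparametric* if three conditions hold. Its normal bundle is flat. Each normal space is tangent to a totally geodesic submanifold, called a *section*. Finally, the nearby parallel manifolds have constant mean curvature in the radial directions.

The *parallel manifold* of $\xi\in\nu M$ is the set of all $\exp\tilde\xi$, where $\tilde\xi$ arises from $\xi$ by parallel translation in $\nu M$. The parallel manifolds *decompose* $X$ if they cover $X$ and any two of them are equal or disjoint. We do not assume that they are closed.

We need two local facts ([HLO], Propositions 2.2 and 2.3 and Corollary 2.6). Let $\xi$ denote short, locally defined, parallel normal fields. Then $\exp\xi(q)\mapsto\exp\xi(q')$ is an isometry between the local sections at $q$ and $q'$. Moreover the Jacobian of $q\mapsto\exp\xi(q)$ is constant.

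If $X$ is real analytic, a local section extends to a totally geodesic isometric immersion $\iota:\Sigma\to X$ of a complete simply connected manifold ([Her]). From now on a section means such an immersion. The constructions in the next proof are close to those of Töben [Tö] for submanifolds with parallel focal structure.

**Proposition 5.1** *Let $X$ be a compact real analytic Riemannian manifold. Let $M$ be a compact connected isoparametric submanifold whose parallel manifolds decompose $X$, and let $\iota:\Sigma\to X$ be a section. Then the closures of the parallel manifolds are the fibres of a manifold submetry $\sigma:X\to Y$. There is a closed group $W$ of isometries of $\Sigma$ such that $\sigma\circ\iota$ induces an isometry $\Sigma/W\to Y$. A continuous function on $\Sigma$ is $W$-invariant if and only if it is constant on the preimage of each parallel manifold.*

**Proof**: Let $\tilde M$ be the universal cover of $M$, and let $o\in\Sigma$ be a point at which $\iota$ is tangent to a normal space of $M$. Parallel translation identifies $T_o\Sigma$ with each normal space of $\tilde M$, and we write $\xi(q)$ for the vector corresponding to $\xi$. Local isometries between complete simply connected analytic manifolds extend globally. Hence there is a smooth surjective map
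$$E:\tilde M\times\Sigma\to X,\qquad E(q,\exp_o\xi)=\exp\xi(q),$$
such that each $E(q,\cdot)$ is a section and one of them is $\iota$. The parallel manifolds are the sets $L_s=E(\tilde M\times\{s\})$.

The derivatives of $E(q,\exp_ot\xi)$ with respect to $q$ are the Jacobi fields with $J(0)\in T_q\tilde M$ and $J'(0)=-A_\xi J(0)$, where $A_\xi$ is the shape operator. They remain orthogonal to the totally geodesic section and form a Lagrangian family in its normal bundle.

Let $j(q,s)$ be the Jacobian of $E(\cdot,s)$ at $q$. Then $j(q,\exp_o\xi)^2$ is analytic in $\xi$, and locally independent of $q$ for small $\xi$. So $j=j(s)$ does not depend on $q$. For a Lagrangian family of Jacobi fields, the order of vanishing of the determinant equals the dimension of the kernel. Thus $E(\cdot,s)$ has constant rank $r(s)$, and $r(s)$ is determined by the values of $j$ along a geodesic from $o$ through $s$. We call $s$ *regular* if $j(s)\ne0$. The regular points are dense.

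Let $W_0$ be the group of isometries $w$ of $\Sigma$ with $L_{ws}=L_s$ for all $s$, and let $W$ be its closure. For each deck transformation $\gamma$ of $\tilde M$ there is an element $\phi_\gamma\in W_0$ which fixes $o$ and satisfies $E(\gamma q,s)=E(q,\phi_\gamma s)$. The closure $K$ of the group of all $\phi_\gamma$ is compact. It preserves $j$, and hence $r$. As $M$ is compact, there is a compact set $Q\subset\tilde M$ with
$$\bar L_s=E(\tilde M\times Ks)=E(Q\times Ks)\quad\text{for all }s .$$

(i) *If $s$ is regular and $L_s=L_{s'}$, then $s'\in W_0s$.*

The set $L_{s'}$ is a countable union of compact discs of dimension $r(s')$. By Baire's theorem one of them contains an open piece of a sheet of $L_s$. Hence $s'$ is regular, and there are $q,q'$ such that $E(\cdot,s)$ at $q$ and $E(\cdot,s')$ at $q'$ have the same image point and the same tangent space. The sections $E(q,\cdot)$ and $E(q',\cdot)$ are then tangent to each other at this point. So there is an isometry $w$ of $\Sigma$ with $ws=s'$ and $E(q,t)=E(q',wt)$ for all $t$. Thus $L_t$ meets $L_{wt}$, the two coincide, and $w\in W_0$.

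(ii) *For all $q,s,t$ we have $d(E(q,s),L_t)=d(s,Wt)$.*

The inequality $\le$ holds because $E(q,\cdot)$ does not increase distances and maps $W_0t$ into $L_t$. Both sides are continuous in $s$ and $t$, so for the converse we may assume that $s$ and $t$ are regular.

A shortest geodesic from $x=E(q,s)$ to $\bar L_t$ ends at a point $E(q',\phi t)$ with $\phi\in K$, and is orthogonal there to the image of $E(\cdot,\phi t)$. Since $\phi t$ is regular, this geodesic lies in the section $E(q',\cdot)$. Hence $x=E(q',s')$ for some $s'$ with $d(s',\phi t)\le d(x,L_t)$. Now $L_{s'}=L_s$, so $s'\in W_0s$ by (i). This proves the inequality $\ge$.

By (ii), the formula $\sigma(E(q,s))=Ws$ defines a submetry $\sigma:X\to\Sigma/W$ with fibres $\bar L_s$. The last assertion of the proposition follows from $W_0s\subset\iota^{-1}(L_s)\subset Ws$.

(iii) *Each fibre $L=\bar L_s$ is a smooth submanifold.*

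On $\tilde M\times Ks$ the map $E$ has constant rank $n=r(s)+\dim Ks$. So $L$ is the union of the interiors of finitely many compact $n$-dimensional discs contained in $L$. Each tangent cone of $L$ therefore lies in a finite union of $n$-planes. As a fibre of a submetry, $L$ has positive reach ([KL], Theorem 1.1). Hence its tangent cones are convex, and short geodesics leaving $L$ in a direction normal to the tangent cone realize the distance from $L$ ([F], Theorem 4.8).

Let $N$ be the interior of one of the discs. By convexity, the tangent cone of $L$ at each $x\in N$ equals $T_xN$. A point close to $x$ and not in $N$ lies on a short geodesic normal to $N$, so it has positive distance from $L$. Thus $L$ coincides with $N$ near $x$. ∎

## 6. The restriction theorem

We first prove a statement in which $\Sigma$ need not be orthogonal to the fibres. It therefore also applies to reductions of Luna-Richardson type. Note that $\Sigma$ may be noncompact.

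**Theorem 6.1** *Let $\sigma:X\to Y$ be a manifold submetry of a compact normal homogeneous space. Let $\iota:\Sigma\to X$ be a totally geodesic isometric immersion of a complete connected manifold. Suppose that $W$ is a closed group of isometries of $\Sigma$ such that $\sigma\circ\iota$ induces an isometry $\Sigma/W\to Y$. Then $\iota^*:C^\Delta(X)^\sigma\to C^\Delta(\Sigma)^W$ is an isomorphism of algebras.*

**Proof**: The map $\sigma\circ\iota$ is a manifold submetry, so $\mathcal P_R(\Sigma)^W\subset\mathcal P_R(Y)$ by (S3). Conversely, an element of $\mathcal P_R(Y)$ lies in $\mathcal P_R(X)$ by Theorem 4.1, and hence restricts to an element of $\mathcal P_R(\Sigma)$. Thus $\iota^*$ is an isomorphism from $C^\Delta(X)^\sigma$ onto $\mathcal P(\Sigma)^W$. Moreover each $\mathcal P_R(\Sigma)^W$ is a finite dimensional space of smooth functions. It remains to show that $\mathcal P(\Sigma)^W=C^\Delta(\Sigma)^W$.

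An orthonormal basis of $\mathfrak g$ gives Killing fields on $X$. Their components $\eta_j$ tangent to $\Sigma$ are Killing fields of $\Sigma$, since $\Sigma$ is totally geodesic. As $X$ is normal homogeneous, they satisfy
$$\sum_j\langle\eta_j,v\rangle^2=|v|^2\qquad\text{for all }v\in T\Sigma . \tag{6.1}$$
Hence $\Sigma$ is homogeneous, $|\eta_j|\le1$, and $\sum|\eta_j|^2=\dim\Sigma$. It follows that
$$\sum_j\nabla_{\eta_j}\eta_j=-\tfrac12\operatorname{grad}\sum_j|\eta_j|^2=0,\qquad\text{so}\qquad\Delta=-\sum_j\eta_j^2\ \text{ on }\Sigma .$$

(i) Let $u\in C^\Delta(\Sigma)^W$. Its components in the eigenspaces are obtained by applying polynomials in $\Delta$ to $u$. So they are $W$-invariant, and bounded because $\Sigma/W$ is compact. We may thus assume that $u$ is a bounded solution of $\Delta u=\lambda u$. By interior estimates and homogeneity there is a constant $C$ such that $\|\operatorname{grad}u'\|\le C\|u'\|$ for all bounded solutions $u'$ of this equation.

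Let $c$ be a unit speed geodesic of $\Sigma$ and put $\eta=\sum_j\langle\dot c(0),\eta_j\rangle\eta_j$. By (6.1), $\eta(c(0))=\dot c(0)$ and $|\eta|\le1$ everywhere. An orbit of a Killing field through a maximum of its length is a geodesic, so $c$ is an orbit of $\eta$. As $\eta$ commutes with $\Delta$, induction gives $\|\eta^nu\|\le C^n\|u\|$. Hence $u\circ c\in\mathcal B_C$, and $u\in\mathcal P(\Sigma)^W$.

(ii) Let $u\in\mathcal P_R(\Sigma)$ be smooth and let $\varphi_t$ be the flow of $\eta_j$. The functions $(u\circ\varphi_t-u)/t$ lie in $\mathcal P_R(\Sigma)$ and are bounded by $R\|u\|$. So their limit $\eta_ju$ lies in $\mathcal P_R(\Sigma)$ too. Consequently $\Delta$ preserves the finite dimensional space $\mathcal P_R(\Sigma)^W$. We show that $\Delta$ is symmetric there for a suitable inner product, and hence diagonalizable.

The group $W$ acts properly and cocompactly on a manifold of nonnegative curvature. So it has polynomial growth and is unimodular. Choose $\chi\ge0$ in $C_c^\infty(\Sigma)$ with $\int_W\chi(ws)\,dw=1$ for all $s$. For a $W$-invariant vector field $Z$, unimodularity gives
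$$\int_\Sigma\chi\operatorname{div}Z=-\int_\Sigma Z\chi=-\int_\Sigma\chi(s)\int_W(Z\chi)(ws)\,dw\,ds=-\int_\Sigma\chi\,Z(1)=0 .$$
Taking $Z=u\operatorname{grad}v-v\operatorname{grad}u$ shows that $\Delta$ is symmetric for the inner product $\int\chi uv$ on $W$-invariant functions. Thus $\mathcal P_R(\Sigma)^W\subset C^\Delta(\Sigma)^W$. ∎

Normal homogeneous spaces are real analytic. So Proposition 5.1 and Theorem 6.1 together give Theorem A:

**Theorem 6.2** *Let $M$ be a compact connected isoparametric submanifold of a compact normal homogeneous space $X$ whose parallel manifolds decompose $X$. Then for any section $\Sigma$, restriction is an isomorphism of algebras $C^\Delta(X)^M\to C^\Delta(\Sigma)^M$.*

**Remarks**:

(i) As in [HLO], eigenfunctions on a section are taken on its universal cover. If the section is embedded, one may use the submanifold itself, since the functions in question and their components in the eigenspaces descend to it.

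(ii) Some assumption on $X$ is necessary. Consider the parallels of a metric $dt^2+\varphi(t)^2d\theta^2$, $0\le t\le\pi$, on $S^2$. The conclusion of the theorem would force $\Delta\cos t=\cos t+\varphi'\varphi^{-1}\sin t$ to be a trigonometric polynomial. This fails if $\varphi$ is not analytic on $(0,\pi)$.

## 7. Isometries between quotients

Let $\sigma:V\to C$ be a conical manifold submetry. Its basic polynomials form a graded algebra $A$ which separates the fibres. By (S4), averaging is an $A$-linear projection of $\mathbb R[V]$ onto $A$, and so $A$ is finitely generated by Hilbert's argument (see [LyR], [MR2]).

**Theorem 7.1** *Let $\sigma:V\to C$ and $\sigma':V'\to C$ be conical manifold submetries onto the same cone, with the same vertex. A function on $C$ is a homogeneous polynomial of degree $d$ on $V$ if and only if it is one on $V'$.*

**Proof**: After taking products with the identity of $\mathbb R^2$, we may assume that the unit spheres of $V$ and $V'$ are connected and that the unit sphere $Y$ of $C$ has positive dimension.

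Let $f$ be a homogeneous polynomial of degree $d$ on $V'$ which is basic. Each geodesic $c$ of $Y$ lifts to a great circle in $V'$. So $f\circ c$ is a trigonometric polynomial of degree at most $d$, and
$$f(c(t+\pi))=(-1)^df(c(t)). \tag{7.1}$$
By Theorem 4.1, $f$ lies in $\mathcal P_d(S)$, where $S$ is the unit sphere of $V$. This space is finite dimensional and $O(V)$-invariant, hence a sum of full spaces of spherical harmonics. Their degrees are at most $d$, as the harmonic $\operatorname{Re}(x_1+ix_2)^j$ shows.

Every point of $S$ lies on a horizontal great circle, so (7.1) gives $f(-x)=(-1)^df(x)$ on $S$. Hence $f=\sum_jh_{d-2j}$ on $S$, with homogeneous harmonic polynomials $h_{d-2j}$ of degree $d-2j$. By homogeneity, $f=\sum_j|x|^{2j}h_{d-2j}$ on $V$. ∎

This proves Theorem C (i), because an isometry $V'/G'\to V/G$ can be arranged to preserve the origins. Indeed, suppose that the origin is sent to $y\ne0$. Then $V/G$ is a cone with vertex $y$, so the segment from $y$ to $0$ extends beyond $0$ as a shortest path. This forces the orbit over $y$ to be a single fixed vector. The translation by its negative induces an isometry of $V/G$ which moves $y$ to $0$.

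The next lemma is due to Schwarz [S] for representations and to Mendes and Radeschi [MR1] for foliations. We adapt the argument of [MR1]. It rests on Tougeron's theorem [Tou]: if $\rho:\Omega\to\Omega'$ is a proper polynomial map between open subsets of euclidean spaces, then $\rho^*C^\infty(\Omega')$ is closed in $C^\infty(\Omega)$.

**Lemma 7.2** *Let $\sigma:V\to C$ be a conical manifold submetry, and let $\rho=(\rho_1,\dots,\rho_N)$ be homogeneous generators of its algebra of basic polynomials. Every smooth basic function $u$ defined near $0$ has the form $h\circ\rho$ near $0$, with $h$ smooth.*

**Proof**: Multiplying by a function of $|x|^2$, we may assume that $u$ is supported in the ball of radius $1/2$. Then $(x,t)\mapsto u(x)$ is a smooth function on the unit sphere of $V\times\mathbb R$, basic for $\sigma\times\mathrm{id}$. Its expansion into spherical harmonics converges in $C^\infty$. By (S4) each term is basic, and hence is a polynomial in $\rho(x)$ and $t$.

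Write $|x|^2=Q(\rho(x))$ with a polynomial $Q$, and substitute $t=(1-Q(\rho))^{1/2}$. On the open unit ball $\Omega$, this exhibits $u$ as a $C^\infty$-limit of functions $h_j\circ\rho$ with $h_j$ smooth on $\Omega'=\{Q<1\}$. The map $\rho:\Omega\to\Omega'$ is proper, so Tougeron's theorem applies. ∎

**Theorem 7.3** *Let $\sigma:X\to Y$ and $\sigma':X'\to Y$ be manifold submetries of complete Riemannian manifolds, and let $f$ be a function on an open subset of $Y$. Then $f\circ\sigma$ is smooth if and only if $f\circ\sigma'$ is smooth.*

**Proof**: Suppose that $f\circ\sigma$ is smooth, and fix $y$ in the domain of $f$. By Theorem 7.1, the differentials of $\sigma$ and $\sigma'$ at all points over $y$ define one and the same graded algebra of functions on $T_yY$. Let $\rho=(\rho_1,\dots,\rho_N)$ be homogeneous generators. For $p\in\sigma^{-1}(y)$, the function $f\circ\exp_y\circ\,\sigma_p=f\circ\sigma\circ\exp_p$ is smooth near $0$. By Lemma 7.2, $f\circ\exp_y=h\circ\rho$ near the vertex, with $h$ smooth.

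Let $L'=\sigma'^{-1}(y)$. Define $\tilde\rho_j$ on the normal bundle $\nu L'$ to be $\rho_j\circ\sigma'_q$ on each $\nu_qL'$. Near the zero section, where the normal exponential map is a local diffeomorphism, we have
$$f\circ\sigma'\circ\exp=h(\tilde\rho_1,\dots,\tilde\rho_N).$$
So it suffices to show that $\tilde\rho_j$ is smooth.

Choose $\varepsilon$ such that $\exp_y$ is a homeomorphism of the $\varepsilon$-ball onto $B(y,\varepsilon)$, and fix $q\in L'$. The map $\sigma'\circ\exp_q$ sends the $\varepsilon$-ball of $\nu_qL'$ onto $B(y,\varepsilon)$ and is smooth over $Y_0$. By Sard's theorem it has a smooth local section over some nonempty open set $U\subset Y_0\cap B(y,\varepsilon)$. Hence $\rho_j\circ\exp_y^{-1}$ is smooth on $U$. Therefore $\tilde\rho_j$ is smooth on the open set
$$\{v\in\nu L'\mid |v|<\varepsilon,\ \sigma'(\exp v)\in U\},$$
which meets every fibre of $\nu L'$.

On each fibre, $\tilde\rho_j$ is a polynomial of the same degree. In a local trivialization, its coefficients are fixed linear combinations of its values at finitely many interpolation points, and these points can be chosen in the open set above. So the coefficients depend smoothly on the base point, and $\tilde\rho_j$ is smooth. ∎

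## Appendix. Basic forms

Let $\sigma:X\to Y$ be a manifold submetry. A smooth differential form $\omega$ on $Y_0$ is *basic* for $\sigma$ if $\sigma^*\omega$ extends smoothly to $X$. It suffices to give $\omega$ on an open dense subset of $Y_0$, since a basic form then extends to $Y_0$ by means of local sections. The same definition applies over open subsets of $Y$. In the conical case we call $\omega$ *polynomial* for $\sigma$ if $\sigma^*\omega$ has polynomial coefficients.

Let $\sigma:V\to C$ be conical, with algebra $A$ and $k=\dim C$. Since $A$ separates the fibres, it has transcendence degree $k$. Choose algebraically independent $\rho_1,\dots,\rho_k\in A$. Then
$$\delta=\det\langle\operatorname{grad}\rho_i,\operatorname{grad}\rho_j\rangle$$
is a nonzero element of $A$. If $\omega$ is a basic $l$-form, its values on these gradients are smooth basic functions. Cramer's rule therefore gives
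$$\delta^l\omega=\sum_Iu_I\,d\rho_{i_1}\wedge\dots\wedge d\rho_{i_l}, \tag{A.1}$$
where the $u_I$ are smooth and basic. They lie in $A$ if $\omega$ is polynomial.

**Lemma A.1** *Two conical manifold submetries $\sigma:V\to C$ and $\sigma':V'\to C$ have the same polynomial forms.*

**Proof**: By Theorem 7.1 they have the same algebra $A$. Let $Z$ be the affine variety of $A\otimes\mathbb C$, and let $\pi:V^{\mathbb C}\to Z$ and $\pi':V'^{\mathbb C}\to Z$ be the natural maps. Since $A$ is a direct summand of a polynomial ring, $Z$ is normal and both maps are surjective. For the same reason $Z$ has rational singularities, by Boutot's theorem [Bou].

Let $\omega$ be polynomial for $\sigma$. By (A.1) it is a rational form on $Z$. We claim that it is regular on the smooth locus of $Z$. For group actions this step goes back to Brion [Br].

Suppose that $\omega$ has a pole along a prime divisor $D\subset Z$. Some component $\tilde D$ of $\pi^{-1}(D)$ dominates $D$. It has codimension one, because $D$ is generically defined by one equation. Near a general point of $\tilde D$ there are holomorphic coordinates $t_i$ on $V^{\mathbb C}$ and $z_i$ on $Z$ such that $D=\{z_1=0\}$ and
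$$\pi(t)=(t_1^e,t_2,\dots,t_k)\quad\text{for some }e\ge1 .$$
A coefficient of $\omega$ with a pole of order $n\ge1$ gives a coefficient of $\pi^*\omega$ with a pole of order $en$ or $en-e+1$. This is impossible, and the claim follows.

By a theorem of Kebekus and Schnell ([KS], Corollary 1.8), a holomorphic form on the smooth locus of a variety with rational singularities extends to any resolution $\tilde Z$. The dominant map $\pi'$ lifts to a rational map into $\tilde Z$. This lift is defined outside a set of codimension two, because $\tilde Z\to Z$ is proper. Hence the rational form $\pi'^*\omega$ has no poles and is polynomial. ∎

We say that $\sigma$ is *foliated* if every vector tangent to a fibre extends to a smooth vector field tangent to all fibres. This holds for orbit maps and for singular Riemannian foliations with closed leaves. So the following theorem contains Theorem C (iii).

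**Theorem A.2** *Two foliated manifold submetries $\sigma:X\to Y$ and $\sigma':X'\to Y$ of complete Riemannian manifolds have the same basic forms.*

**Proof**: Let $\omega$ be a basic $l$-form for $\sigma$. Fix $p'\in X'$, put $y=\sigma'(p')$, and choose $p\in\sigma^{-1}(y)$. Let $V$ and $V'$ be the normal spaces to the fibres at $p$ and $p'$. The flows of vector fields tangent to the fibres give a chart $(t,v)\in\mathbb R^m\times V'$ around $p'$ in which
$$\sigma'(t,v)=\exp_y\sigma'_{p'}(v).$$
The form $\bar\omega=\exp_y^*\omega$ is defined on an open dense subset of a ball in $T_yY$. It is basic for $\sigma_p$, since $\sigma_p^*\bar\omega=\exp_p^*\sigma^*\omega$. In our chart, $\sigma'^*\omega$ is the pull back of $\bar\omega$ under $(t,v)\mapsto\sigma'_{p'}(v)$.

(i) The homogeneous terms of the Taylor series of $\sigma_p^*\bar\omega$ at $0$ are obtained successively as limits of rescalings of basic forms. Homotheties descend to $T_yY$, so these terms are pull backs of polynomial forms for $\sigma_p$. By Lemma A.1 they are polynomial for $\sigma'_{p'}$ too. Both maps are Riemannian submersions over the regular part, so they preserve the norms of forms.

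Consequently, for every $N$, the form $\sigma'^*\omega$ differs near $p'$ from a smooth form by a term of size $O(d(\cdot,p')^N)$. This holds at every point $p'$ over the domain of $\omega$.

(ii) Apply (A.1) to $\bar\omega$ and $\sigma_p$. By Theorems 7.1 and 7.3, $\delta$ and the $\rho_i$ are polynomials on $V'$, and the $u_I$ are smooth near $0\in V'$. So $\delta^l\sigma'^*\omega$ extends to a smooth form $\eta$ in our chart. By (i), at every point of the chart each finite jet of $\eta$ is divisible by the polynomial $\delta^l$.

By Whitney's spectral theorem, the coefficients of $\eta$ lie in the closure of the ideal of smooth functions generated by $\delta^l$. An ideal generated by a polynomial is closed. (For both results see [Ma], Chapters II and VI.) Hence $\sigma'^*\omega=\eta/\delta^l$ extends smoothly near $p'$. ∎
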